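\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corA}{Corollary A$'$}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corB}{Corollary B$'$}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathcal{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\overline{d_n}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\GW}{GW}

\begin{document}

\title{The structure of low-complexity Gibbs states on tensor products}
\author{Claude}
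\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\HH_1,\dots,\HH_n$ be finite-dimensional Hilbert spaces, and fix on each of them a measurement with outcomes in a finite set $K_i$. A function $f$ on $\prod_iK_i$ then determines an operator $\hat f$ on the tensor product, and for suitable measurements every Hamiltonian has this form. Let $\rho\propto\e^H$ be the Gibbs state of $H$, where $H$ is $\hat f$ plus arbitrary one-site terms.

We show that a width $w(f)$ of the set of discrete gradients of $f$ controls the distance of $\rho$ from mean-field behaviour. Some product state attains the log-partition function to within $w(f)$. The state $\rho$ has relative entropy $O(1+w(f))$ with respect to a mixture of product states whose weights have entropy $O(1+w(f))$, and a similar approximation holds in transportation distance. The constants are absolute, and no symmetry, locality or high temperature is assumed. This brings the theory of Chatterjee--Dembo, Eldan and Austin to quantum systems.

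For two-body Hamiltonians with local dimension $d$ on a graph of average degree $\Delta$, the method shows that product states give the ground energy, and the free energy at every temperature, with error $O(\sqrt{d\log d/\Delta})$ per edge. The theorem of Brand\~ao and Harrow gives $O((d^2\log d/\Delta)^{1/3})$. We show that the new exponent of $\Delta$ is optimal, and that the new threshold $\Delta\gg d\log d$ is optimal up to the logarithm.
\end{abstract}

\maketitle

\section{Introduction}

Let $\HH_1,\dots,\HH_n$ be finite-dimensional complex Hilbert spaces, which we call sites, and let $\HH$ be their tensor product. A state is a positive operator of trace one, and a product state is one of the form $\xi=\xi_1\otimes\dots\otimes\xi_n$. Mixtures of product states are called separable. We write $S(\omega)=-\tr\omega\log\omega$ for von Neumann entropy, $\D(\omega\,\|\,\omega')=\tr\omega(\log\omega-\log\omega')$ for relative entropy, and $\Ent$ for Shannon entropy. Logarithms are natural. The operator norm is $\|\cdot\|$ and the trace norm is $\|\cdot\|_1$.

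A Hermitian operator $H$ on $\HH$ has a partition function, a Gibbs state and a free energy functional:
\[
Z:=\tr\e^H,\qquad \rho:=\e^H/Z,\qquad \Phi(\omega):=\tr H\omega+S(\omega).
\]
The maximum of $\Phi$ is $\log Z$, and it is attained at $\rho$. The mean-field approximation keeps only product states in this maximization. One wants to know when that is accurate, and what it then says about $\rho$.

Suppose first that $H$ is diagonal in a product basis, so that it is a function $f$ on a product space. Chatterjee and Dembo~\cite{CD}, Eldan~\cite{Eld} and Austin~\cite{Aus} found a general answer in this case. It suffices that the set of discrete gradients of $f$ be small. By~\cite{Eld,Aus}, the Gibbs measure is then close to a mixture of few product measures. Austin's proof applies to all product spaces. It rests on conditioning the measure and on an exact formula for the law of one coordinate given the rest, and a quantum Gibbs state offers neither. In this paper we prove a theorem of the same kind without commutativity.

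To state it, fix for each $i$ a finite set $K_i$ and a \textbf{measurement} $(M_i(y))_{y\in K_i}$, meaning a family of positive operators on $\HH_i$ whose sum is the identity. For $f:\prod_iK_i\to\R$ put
\[
\hat f:=\sum_x f(x)\,M_1(x_1)\otimes\dots\otimes M_n(x_n).
\]
In the language of~\cite{Lieb}, $f$ is an upper symbol of $\hat f$. Our Hamiltonians are
\begin{equation}\label{eq:H}
H=\hat f+\sum_{i=1}^n h_i,
\end{equation}
where $h_i$ is an arbitrary Hermitian operator on site $i$. The $h_i$ take the place of the reference measures in~\cite{Aus}.

If each $M_i$ consists of the projections onto an orthonormal basis and the $h_i$ are diagonal, this is the classical setting. With the same $M_i$ and non-diagonal $h_i$, it is an arbitrary classical model in a transverse field. If the operators $M_i(y)$ span all the Hermitian operators on $\HH_i$ for each $i$, then every Hamiltonian has the form~\eqref{eq:H}.

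We use the discrete gradient of~\cite{Aus}. Choose points $\ast_i\in K_i$, and let $\partial_if(x,y)$ be the value of $f$ at $x$ with $x_i$ changed to $y$, minus its value at $x$ with $x_i$ changed to $\ast_i$. For $\nu=(\nu_1,\dots,\nu_n)$ with $\nu_i\in\R^{K_i}$, define
\[
\langle\nu,\nabla f(x)\rangle:=\sum_{i=1}^n\sum_{y\in K_i}\nu_i(y)\,\partial_if(x,y),
\qquad
\|\nu\|_f:=\max_{x,x'}\,\big\langle\nu,\nabla f(x)-\nabla f(x')\big\rangle .
\]
The second expression is a seminorm. Call a random sequence $\nu$ \textbf{admissible} if it is a martingale difference sequence for some filtration and each $\nu_i$ is a difference of two probability vectors on $K_i$. The \textbf{width} of $f$ is
\[
w(f):=\sup\big\{\E\|\nu\|_f:\ \nu\text{ admissible}\big\}.
\]
It does not depend on the points $\ast_i$, and it vanishes when $f$ is a sum of one-site functions. We regard $f$ as having low complexity when $w(f)\ll n$. Section~\ref{sec:width} shows that $w(f)$ is at most a constant times Eldan's Gaussian-width complexity, and that it is small under Austin's covering hypothesis if the partial derivatives are bounded.

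Two more notions enter the theorem. For $A\subseteq[n]$, the mutual information of $\rho$ between $A$ and its complement is $I(A:A^c):=S(\rho_A)+S(\rho_{A^c})-S(\rho)$, where $\rho_A$ denotes the marginal on $A$. Next, following De Palma, Marvian, Trevisan and Lloyd~\cite{DMTL}, a traceless Hermitian operator $\Theta$ has the norm
\[
\|\Theta\|_{W_1}:=\min\Big\{\frac12\sum_i\|\Theta^{(i)}\|_1:\ \Theta=\sum_i\Theta^{(i)},\ \Theta^{(i)}\text{ Hermitian},\ \tr_i\Theta^{(i)}=0\Big\}.
\]
We put $\dbar(\omega,\omega'):=\|\omega-\omega'\|_{W_1}/n$. On diagonal states this is the transportation metric over the normalized Hamming distance.

\begin{thmA}
Let $\rho$ be the Gibbs state of~\eqref{eq:H}, and let $\kappa:=1+w(f)$. There is an absolute constant $C$ such that the following hold.
\begin{enumerate}
\item[a)] With the maximum taken over product states,
\[
0\le\log Z-\max_\xi\Phi(\xi)\le w(f).
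\]
\item[b)] If $A$ is a uniformly random subset of $[n]$, then $\E\,I(A:A^c)\le4w(f)$.
\item[c)] There are finitely many product states $\xi^{j}$, and probability vectors $p$ and $p'$ of entropy at most $C\kappa$, such that
\[
\dbar\Big(\rho,\sum_jp_j\xi^{j}\Big)\le C\sqrt{\kappa/n},\qquad
\D\Big(\rho\,\Big\|\,\sum_jp'_j\xi^{j}\Big)\le C\kappa,\qquad
\sum_jp_j\,\D(\xi^{j}\,\|\,\rho)\le C\kappa .
\]
\end{enumerate}
\end{thmA}

The dimensions of the sites do not appear in these bounds, and neither does any Lipschitz constant of $f$. The middle inequality in (c) says in particular that the relative entropy of entanglement of $\rho$, over all $n$ sites, is $O(1+w(f))$. The last one says that the terms of the mixture nearly solve the mean-field variational problem. The entropy bound on $p$ can be exchanged for a bound on the number of terms.

\begin{corA}
If $1+w(f)\le\eps n$, then $\rho$ is within $C\sqrt\eps$ in $\dbar$ of a mixture of at most $\e^{\sqrt\eps\,n}$ product states, where $C$ is absolute.
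\end{corA}

For example, take a two-body Hamiltonian on a $\Delta$-regular graph, with sites of fixed dimension and edge terms of norm at most $\beta/\Delta$. Then $w(f)=O(\beta n/\sqrt\Delta)$, so Theorem A describes its Gibbs state at every fixed temperature once $\Delta$ is large. In the two-body case the construction behind part (a) can be analysed more exactly, and this yields a monogamy inequality for arbitrary states.

\begin{thmB}
Let $d\ge2$, and let $\omega$ be a state on $(\C^d)^{\otimes n}$. There is a random product state $\xi$ with $\E S(\xi)\ge S(\omega)$ whose mean $\sigma:=\E\xi$ has the same one-site marginals as $\omega$ and satisfies
\[
\sum_{i<j}\|\omega_{ij}-\sigma_{ij}\|_1^2\le81\,d\log d\qquad\text{for every }j\in[n],
\]
where the sum is over $i$.
\end{thmB}

\begin{corB}
Let $H=\sum_jh_j+\sum_{i<j}h_{ij}$ be a two-body Hamiltonian on $(\C^d)^{\otimes n}$, and let $\beta>0$. Then both
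\[
\lambda_{\max}(H)-\max_\xi\tr H\xi
\qquad\text{and}\qquad
\frac1\beta\log\tr\e^{\beta H}-\max_\xi\Big[\tr H\xi+\frac1\beta S(\xi)\Big]
\]
are at most $9\sqrt{d\log d}\,\sum_j\big(\sum_{i<j}\|h_{ij}\|^2\big)^{1/2}$, where $\xi$ ranges over product states. If the $h_{ij}$ have norm at most one and live on the edges of a graph of average degree $\Delta$, the error per edge is at most $13\sqrt{d\log d/\Delta}$.
\end{corB}

Proposition~\ref{prop:sharp} gives qubit Hamiltonians with error at least $1/(5\sqrt\Delta)$ per edge, and Hamiltonians with $\Delta=d-1$ and error $1$ per edge. It also shows that part (a) of Theorem A is sharp up to a constant factor.

Section~\ref{sec:tools} collects four tools, and Section~\ref{sec:A} proves Theorem A. Section~\ref{sec:width} estimates the width, and Section~\ref{sec:two} treats two-body Hamiltonians. Section~\ref{sec:fixed} shows that the terms of the mixture nearly satisfy the Hartree equations. Section~\ref{sec:ld} deduces a nonlinear large deviation theorem for the spectrum of $\hat f$.

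\subsection*{Comparison with earlier work}

Mean-field theory is exact in the limit for permutation-invariant quantum systems~\cite{FSV,RW}. Without symmetry, the central result is that of Brand\~ao and Harrow~\cite{BH}. On a $\Delta$-regular graph they approximate the ground energy by a product state with error $O((d^2\log d/\Delta)^{1/3})$ per edge. Free energies of dense models are studied in~\cite{BCGW,Ber}, and Bergamaschi~\cite{Ber} obtains an error $O(n^{(k-1)/3}m^{2/3})$ for $m$ bounded $k$-body terms. These are the best general bounds known to us. Theorem A and Lemma~\ref{lem:width} replace the last one by $O(n^{(k-1)/2}m^{1/2})$. They also apply to sparse or non-local Hamiltonians for which such bounds are empty. Those earlier papers contain algorithms as well, whereas our results concern existence only.

Brand\~ao and Harrow adapt the method of correlation rounding~\cite{RT}. They measure some of the sites, discard them, and use the chain rule to show that the remaining sites are nearly uncorrelated. The exponent $1/3$ comes from balancing the discarded sites against the leftover correlation. We also rely on measurement and the chain rule, but we discard nothing: each site is replaced by the conditional state that it has just before its own measurement.

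For the discrete cube, part (a) of Theorem A is essentially a theorem of Augeri~\cite{Aug}, whose bound is linear in the Rademacher width of the gradients. Our argument for (a) is a quantum counterpart of her transportation approach. The quantity $w(f)$ is a sequential Rademacher complexity of the kind studied in~\cite{CL,RST}. Gradual exposure of coordinates is also the basis of the entropy methods for lower tails in~\cite{KS,KP}.

Parts (b) and (c) are modelled on Theorem A of~\cite{Aus}, with the mutual information across a random bisection in the role of dual total correlation. Under the covering hypothesis, Austin's classical result is stronger than ours in two respects. It decomposes the Gibbs measure exactly, and its error is $(\eps+\delta)n$ where Lemma~\ref{lem:width} gives $O((L\sqrt\eps+\delta)n)$. Part (b) may also be compared with the thermal area law~\cite{WVHC}. In the example after Corollary A$'$, that law bounds $I(A:A^c)$ by $O(\beta n)$, and we gain a factor $\sqrt\Delta$.

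\section{Four tools for the proof of Theorem A}\label{sec:tools}

\subsection{Conditional states and conditional entropy}

The facts in this subsection are standard; see~\cite{Wat}. Let $\omega$ be a state on $\HH$. Measuring every site produces a random point $X\in\prod_iK_i$ with
\[
\PP(X=x)=\tr\big[\omega\,M_1(x_1)\otimes\dots\otimes M_n(x_n)\big].
\]
Thus $\tr\hat f\omega=\E f(X)$.

Let $T$ and $B$ be disjoint sets of sites, and let $Y$ be a function of $X_T=(X_i)_{i\in T}$. Let $M_T(y)$ be the sum of $\bigotimes_{i\in T}M_i(x_i)$ over those $x_T$ for which $Y=y$. The \textbf{conditional state} $\omega_B^Y$ is the random state on $B$ that equals $\tr_{B^c}[\omega M_T(y)]/\PP(Y=y)$ on the event $\{Y=y\}$. It satisfies
\[
\PP(X_i=a\mid Y)=\tr\big[\omega_i^YM_i(a)\big]\quad(i\notin T),\qquad
\E[\omega_B^Y\mid Y']=\omega_B^{Y'}\quad(Y'\text{ a function of }Y).
\]
All conditional states are functions of the one classical variable $X$. We may therefore use several of them together, even if they refer to incompatible choices of which sites to leave unmeasured.

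Write $S(B\mid T):=S(\omega_{B\cup T})-S(\omega_T)$ and $S(B\mid Y):=\E S(\omega_B^Y)$. Strong subadditivity implies that conditional entropy cannot decrease when a channel is applied to the conditioning system. Hence, for $R$ disjoint from $B\cup T$,
\begin{equation}\label{eq:dp1}
S(B\cup R\mid Y)-S(R\mid Y)\ \ge\ S(B\mid T\cup R)\ \ge\ S(B\mid B^c).
\end{equation}
Together with subadditivity, the case $R=\emptyset$ gives
\begin{equation}\label{eq:dp2}
\sum_{i\in B}S(i\mid Y)\ \ge\ S(B\mid T)\ \ge\ S(B\mid B^c).
\end{equation}
Similarly, the Shannon mutual information between $X_A$ and $X_{A^c}$ is at most $I(A:A^c)$. If $Y'$ is a function of $Y$, then
\begin{equation}\label{eq:refine}
\E\,\D(\omega_i^Y\,\|\,\omega_i^{Y'})=S(i\mid Y')-S(i\mid Y).
\end{equation}
We also use Pinsker's inequality $\|\omega-\omega'\|_1^2\le2\D(\omega\,\|\,\omega')$.

\subsection{The variational principle applied to conditional states}

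Since $\log\rho=H-\log Z$, every state $\omega$ satisfies
\begin{equation}\label{eq:gibbs}
\D(\omega\,\|\,\rho)=\log Z-\Phi(\omega).
\end{equation}
We apply this identity to random product states of the following kind.

\begin{lem}\label{lem:round}
Let $X$ be the outcome of measuring a state $\omega$. For each $i$ let $Y_i$ be a function of $X_{[n]\setminus i}$, and put
\[
\xi:=\bigotimes_i\omega_i^{Y_i},\qquad \nu_i:=\delta_{X_i}-\PP(X_i=\cdot\mid Y_i).
\]
Then, for any fixed $x^0\in\prod_iK_i$,
\begin{equation}\label{eq:pointwise}
\big|f(X)-\tr\hat f\xi-\langle\nu,\nabla f(x^0)\rangle\big|\le\|\nu\|_f .
\end{equation}
If $\omega=\rho$, then
\begin{equation}\label{eq:round}
\E\,\D(\xi\,\|\,\rho)+\sum_iS(i\mid Y_i)-S(\rho)\le\E\|\nu\|_f .
\end{equation}
\end{lem}

\begin{proof}
For $u\in[0,1]$, let $\pi_u$ be the product of the probability vectors $\PP(X_i=\cdot\mid Y_i)+u\nu_i$. The integral of $f$ against $\pi_0$ is $\tr\hat f\xi$, and against $\pi_1$ it is $f(X)$. Each $\nu_i$ has total mass zero, and $\partial_if(x,\cdot)$ does not depend on $x_i$. Differentiation in $u$ therefore gives
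\[
f(X)-\tr\hat f\xi=\int_0^1\!\!\int\langle\nu,\nabla f(x)\rangle\,\pi_u(dx)\,du ,
\]
and~\eqref{eq:pointwise} follows.

We have $\E\nu_i=0$ and $\E\omega_i^{Y_i}=\omega_i$. So neither the linear term in~\eqref{eq:pointwise} nor the operators $h_i$ contribute to $\tr H\omega-\E\tr H\xi$, and this difference is at most $\E\|\nu\|_f$. When $\omega=\rho$, identity~\eqref{eq:gibbs} shows that the difference equals the left-hand side of~\eqref{eq:round}.
\end{proof}

\subsection{A transportation inequality}

The next lemma is the quantum Marton inequality of~\cite{DMTL}, with the same proof, in a form that leaves some sites untouched.

\begin{lem}\label{lem:marton}
Let $\omega$ be a state on the sites $B\cup R$, where $B\cap R=\emptyset$, and put $\omega':=\bigotimes_{i\in B}\omega_i\otimes\omega_R$. Then
\[
\|\omega-\omega'\|_{W_1}\le\min\Big\{|B|,\ \Big(\frac{|B|}2\Big[\sum_{i\in B}S(\omega_i)+S(\omega_R)-S(\omega)\Big]\Big)^{1/2}\Big\}.
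\]
Any two product states satisfy $\|\xi-\eta\|_{W_1}\le\frac12\sum_i\|\xi_i-\eta_i\|_1$.
\end{lem}

\begin{proof}
Label $B$ as $\{1,\dots,b\}$ and let $R_i:=\{i+1,\dots,b\}\cup R$. Then $\omega-\omega'$ is the sum of the operators
\[
\Theta^{(i)}:=\omega_1\otimes\dots\otimes\omega_{i-1}\otimes\big(\omega_{R_{i-1}}-\omega_i\otimes\omega_{R_i}\big),
\]
and $\tr_i\Theta^{(i)}=0$. We have $\frac12\|\Theta^{(i)}\|_1\le1$. By Pinsker's inequality we also have $\frac12\|\Theta^{(i)}\|_1\le\sqrt{I_i/2}$, where $I_i:=S(\omega_i)+S(\omega_{R_i})-S(\omega_{R_{i-1}})$. The $I_i$ add up to the bracket in the statement, so Cauchy--Schwarz gives the first assertion. For the second, change one factor at a time.
\end{proof}

Directly from the definition, tensoring an operator with a state on further sites does not increase its $W_1$ norm.

\subsection{Simulating a channel with little entropy}

The last tool is classical. It is the strong functional representation lemma of Li and El Gamal~\cite[Theorem 1]{LEG}. Their bound is $I+\log_2(I+1)+4$ bits, which we weaken and convert to natural units.

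\begin{lem}\label{lem:sfrl}
Let $U$ and $V$ be finite-valued random variables with mutual information $I$. There are a random variable $\Omega$ independent of $U$ and a function $\varphi$ such that $(U,\varphi(U,\Omega))$ has the law of $(U,V)$ and
\[
\Ent\big(\varphi(U,\Omega)\,\big|\,\Omega\big)\le3I+3 .
\]
\end{lem}

\section{Proof of Theorem A}\label{sec:A}

In this section all entropies and conditional states refer to $\rho$. We write $w:=w(f)$, and $a\lesssim b$ means that $a\le Cb$ for an absolute constant $C$.

Here is an outline. Inequality~\eqref{eq:round} says that if the $Y_i$ predict the outcomes well in the seminorm $\|\cdot\|_f$, then $\sum_iS(i\mid Y_i)$ cannot be much larger than $S(\rho)$. Taking $Y_i$ to be the whole past gives part (a). The main observation is that a random sample of the past predicts almost as well. So a site has nearly the same entropy given a few classical outcomes as it has given a large part of the quantum system, and this leads to part (b).

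For part (c), we measure each half of the system to obtain a short description of the other half. This destroys the state, so more is needed to compare the resulting mixture with $\rho$ in $\dbar$. We start by measuring very few sites. That gives enough information to measure and re-prepare a block of the same size at small cost, and we continue by doubling.

\subsection{Measuring the sites in order}

Take $Y_i:=X_{[i-1]}$ in Lemma~\ref{lem:round}. Then $\nu$ is admissible, so $\E\|\nu\|_f\le w$. By~\eqref{eq:dp2} and the chain rule,
\begin{equation}\label{eq:chain}
\sum_iS(i\mid X_{[i-1]})\ge\sum_iS(i\mid[i-1])=S(\rho).
\end{equation}
Hence~\eqref{eq:round} gives $\E\,\D(\xi\,\|\,\rho)\le w$. In view of~\eqref{eq:gibbs}, this proves part (a). Note that~\eqref{eq:chain} is valid for every state.

\subsection{Measuring a random sample}

For $A\subseteq[n]$, let
\[
\nu_i^A:=\delta_{X_i}-\PP(X_i=\cdot\mid X_{A\cap[i-1]}),
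\]
where the conditional probability is computed with $A$ held fixed. For $B\subseteq[n]$, let $1_B\nu^A$ be the sequence obtained by setting the terms with $i\notin B$ to zero. A \textbf{$t$-sample} is a random subset of $[n]$, independent of $X$, that contains each site independently with probability $t$.

\begin{prop}\label{prop:sample}
If $A$ is a $t$-sample with $0<t\le1$, then
\begin{align}
t\sum_i\E\,S(i\mid X_{A\cap[i-1]})&\le tS(\rho)+2w,\label{eq:s1}\\
\E\,S(\rho_A)&\le tS(\rho)+2w.\label{eq:s2}
\end{align}
If $t=1/2$, then also $\E\|1_{A^c}\nu^A\|_f\le3w$.
\end{prop}

\begin{proof}
Let $s_i$ be the indicator of $i\in A$. The sequence $(s_i\nu_i^A)_i$ is admissible for the filtration $\sigma(A,X_{A\cap[i]})$. The sequence $((s_i-t)\nu_i^A)_i$ is admissible for the filtration $\sigma(X,s_1,\dots,s_i)$, because $\nu_i^A$ is determined by $X$ and $s_1,\dots,s_{i-1}$. In both cases we use that the differences of probability vectors form a symmetric convex set. Since
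\[
t\,\nu_i^A=s_i\nu_i^A-(s_i-t)\nu_i^A,
\]
we get $t\,\E\|\nu^A\|_f\le2w$. Apply~\eqref{eq:round} with $Y_i=X_{A\cap[i-1]}$ for each fixed $A$, drop the relative entropy, and average over $A$. This gives~\eqref{eq:s1}.

Next, the chain rule and~\eqref{eq:dp2} give $S(\rho_A)\le\sum_is_i\,S(i\mid X_{A\cap[i-1]})$. The two factors in each summand are independent, so~\eqref{eq:s2} follows from~\eqref{eq:s1}. The last assertion follows from the identity $1-s_i=s_i-2(s_i-\frac12)$.
\end{proof}

Applying~\eqref{eq:s2} with $t=1/2$ to both $A$ and $A^c$ proves part (b).

For disjoint sets $A$ and $B$, define
\[
\Gamma(A,B):=\sum_{i\in B}S(i\mid X_A)-S(B\mid B^c).
\]
This is non-negative by~\eqref{eq:dp2}. It measures how far the sites of $B$ are, once $A$ has been measured, from being independent of each other and of everything else.

\begin{lem}\label{lem:gamma}
Let $0<t\le1/2$. Place each site independently in $A$ with probability $t$, in $B$ with probability $t$, and otherwise in neither. Then $\E\,\Gamma(A,B)\le4w$.
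\end{lem}

\begin{proof}
For $i\in B$ we have $S(i\mid X_A)\le S(i\mid X_{A\cap[i-1]})$, and the latter quantity is independent of the event $i\in B$. By~\eqref{eq:s1}, the sum in $\Gamma(A,B)$ has mean at most $tS(\rho)+2w$. The set $B^c$ is a $(1-t)$-sample, so~\eqref{eq:s2} gives
\[
\E\,S(B\mid B^c)=S(\rho)-\E\,S(\rho_{B^c})\ge tS(\rho)-2w.\qedhere
\]
\end{proof}

\subsection{Construction of the mixture}

\begin{proof}[Proof of part (c)]
\emph{Step 1: a sequence of blocks.} Give the sites independent levels $\ell_i$, with $\PP(\ell_i=k)=2^{-k}$ for $1\le k\le n$ and $\PP(\ell_i=n+1)=2^{-n}$. Put
\[
B_k:=\{i:\ell_i=k\},\qquad A_k:=\{i:\ell_i>k\}.
\]
Thus $A_{n+1}=\emptyset$, $A_0=[n]$ and $A_{k-1}=A_k\cup B_k$. For $1\le k\le n$, Lemma~\ref{lem:gamma} applies to $(A_k,B_k)$ with $t=2^{-k}$. Write $\Gamma_k:=\Gamma(A_k,B_k)$, and put $A:=A_1$ and $B:=B_1=A^c$. Consider the following functions of the levels:
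\[
T_1:=|B_{n+1}|+\sum_{k=1}^n\sqrt{|B_k|\,\Gamma_k},\qquad T_2:=I(A:B),\qquad
T_3:=\E_X\|1_B\nu^A\|_f+\E_X\|1_A\nu^B\|_f .
\]
By Cauchy--Schwarz, $\E T_1\le1+\sum_k\sqrt{2^{-k}n\cdot4w}\le1+5\sqrt{nw}$. We have already shown that $\E T_2\le4w$ and $\E T_3\le6w$. By Markov's inequality we can fix the levels so that
\[
T_1\lesssim\sqrt{n\kappa},\qquad T_2\lesssim\kappa,\qquad T_3\lesssim\kappa .
\]
From now on the sets $A_k$ and $B_k$ are not random.

\smallskip
\emph{Step 2: short descriptions of the two halves.} For $y\in\prod_{i\in B}K_i$, write $\delta_y$ for the sequence with entries $\delta_{y_i}$ on $B$ and zero elsewhere. Then $1_B\nu^A=\delta_{X_B}-g(X_A)$ for some function $g$.

Apply Lemma~\ref{lem:sfrl} to $(U,V)=(X_A,X_B)$, whose mutual information is at most $T_2$, and take $\Omega$ independent of all of $X$. Both $\varphi(X_A,\Omega)$ and $X_B$ have the same joint law with $X_A$. The triangle inequality through $g(X_A)$ therefore gives
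\[
\E\|\delta_{X_B}-\delta_{\varphi(X_A,\Omega)}\|_f\le2T_3 .
\]
Fixing a suitable value of $\Omega$, we obtain a function $Y$ of $X_A$ with
\[
\Ent(Y)+\E\|\delta_{X_B}-\delta_Y\|_f\le3T_2+3+2T_3\lesssim\kappa .
\]
By Jensen's inequality, $\E\big\|\E[\delta_{X_B}\mid Y]-\delta_Y\big\|_f\le\E\|\delta_{X_B}-\delta_Y\|_f$. Hence
\begin{equation}\label{eq:label}
\Ent(Y)\lesssim\kappa,\qquad\E\big\|\delta_{X_B}-\E[\delta_{X_B}\mid Y]\big\|_f\lesssim\kappa .
\end{equation}
Exchanging $A$ and $B$ gives a function $Y'$ of $X_B$ with the corresponding properties.

Define $\eta_i:=\rho_i^{Y}$ for $i\in B$ and $\eta_i:=\rho_i^{Y'}$ for $i\in A$. The product state $\eta:=\bigotimes_i\eta_i$ is a function of $(Y,Y')$. We index the states $\xi^j$ of the theorem by pairs $j=(y,y')$ consisting of a possible value of $Y$ and a possible value of $Y'$. Let $p$ be the law of $(Y,Y')$, and let $p'$ be the product of its two marginals. Both have entropy at most $\Ent(Y)+\Ent(Y')\lesssim\kappa$.

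\smallskip
\emph{Step 3: the entropy of the product states.} By~\eqref{eq:dp2}, the numbers
\[
e_B:=\sum_{i\in B}S(i\mid Y)-S(B\mid A),\qquad e_A:=\sum_{i\in A}S(i\mid Y')-S(A\mid B)
\]
are non-negative. Since $S(B\mid A)+S(A\mid B)=S(\rho)-T_2$, we have
\begin{equation}\label{eq:eAB}
\E S(\eta)-S(\rho)=e_A+e_B-T_2 .
\end{equation}
Apply~\eqref{eq:round} to $\eta$, and bound its right-hand side by~\eqref{eq:label} and the analogue for $Y'$. This gives
\begin{equation}\label{eq:three}
\E\,\D(\eta\,\|\,\rho)+e_A+e_B\lesssim\kappa ,
\end{equation}
which contains the third inequality of part (c).

\smallskip
\emph{Step 4: relative entropy.} The mixture with weights $p'$ is $\sigma_A\otimes\sigma_B$, where $\sigma_A:=\E\eta_A$ and $\sigma_B:=\E\eta_B$. All the conditional states here are invertible, because $\rho$ is. Write $\rho_B^y$ and $\eta_B^y$ for the values of $\rho_B^Y$ and $\eta_B$ on $\{Y=y\}$. We have $\sigma_B\ge\PP(Y=y)\,\eta_B^y$, and $\eta_B^y$ is the product of the marginals of $\rho_B^y$. The logarithm is operator monotone, so
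\[
-\tr\rho_B^y\log\sigma_B\le-\log\PP(Y=y)+S(\eta_B^y).
\]
Average this over $y$, and argue in the same way on $A$. Using~\eqref{eq:eAB} and~\eqref{eq:three}, we find
\begin{align*}
\D(\rho\,\|\,\sigma_A\otimes\sigma_B)&=-S(\rho)-\tr\rho_A\log\sigma_A-\tr\rho_B\log\sigma_B\\
&\le\E S(\eta)-S(\rho)+\Ent(Y)+\Ent(Y')\lesssim\kappa .
\end{align*}
This is the second inequality of part (c).

\smallskip
\emph{Step 5: replacing the blocks one at a time.} For $i\in B_k$ let $q_i:=\rho_i^{X_{A_k}}$. Write $q_T:=\bigotimes_{i\in T}q_i$, and define
\[
\tau_k:=\E\big[q_{A_k}\otimes\rho_{A_k^c}^{X_{A_k}}\big]\qquad(0\le k\le n+1).
\]
Then $\tau_{n+1}=\rho$ and $\tau_0=\E\,q_{[n]}$. Let $k\ge1$ and $R:=A_{k-1}^c$. The state $q_{A_{k-1}}$ is a function of $X_{A_k}$, so we may average over $X_{B_k}$ first in the definition of $\tau_{k-1}$. This gives
\[
\tau_k-\tau_{k-1}=\E\Big[q_{A_k}\otimes\Big(\rho^{X_{A_k}}_{B_k\cup R}-q_{B_k}\otimes\rho_R^{X_{A_k}}\Big)\Big].
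\]
Apply Lemma~\ref{lem:marton} inside the expectation. For $k\le n$, the mean of the bracket in that lemma is
\[
\sum_{i\in B_k}S(i\mid X_{A_k})+S(R\mid X_{A_k})-S(B_k\cup R\mid X_{A_k}),
\]
which is at most $\Gamma_k$ by~\eqref{eq:dp1}. For $k=n+1$ we use the bound $|B_{n+1}|$ instead. Summing over $k$, with Jensen's inequality for the square roots, we obtain
\begin{equation}\label{eq:hybrid}
\|\rho-\E\,q_{[n]}\|_{W_1}\le T_1 .
\end{equation}

\smallskip
\emph{Step 6: comparing $q_i$ with $\eta_i$.} For $i\in B$, the state $q_i$ is conditioned on $X_A$, of which $Y$ is a function. By~\eqref{eq:refine} and~\eqref{eq:dp2},
\[
\sum_{i\in B}\E\,\D(q_i\,\|\,\eta_i)=\sum_{i\in B}\big[S(i\mid Y)-S(i\mid X_A)\big]\le e_B .
\]
For $i\in B_k$ with $k\ge2$, introduce $q_i^+:=\rho_i^{X_{A_k\cup B}}$. Its conditioning refines that of $q_i$ and that of $\eta_i$. The same two facts give
\[
\sum_{i\in B_k}\E\,\D(q_i^+\,\|\,q_i)\le\Gamma_k\qquad(2\le k\le n)
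\]
and, with the chain rule,
\[
\sum_{i\in A}\E\,\D(q_i^+\,\|\,\eta_i)\le\sum_{i\in A}S(i\mid Y')-\sum_{k=2}^{n+1}S(B_k\mid A_k\cup B)=e_A .
\]
Apply Pinsker's inequality and Cauchy--Schwarz to these three estimates, and bound $\frac12\|q_i^+-q_i\|_1$ by $1$ for $i\in B_{n+1}$. The result is
\[
\frac12\sum_i\E\|q_i-\eta_i\|_1\le\sqrt{ne_B}+T_1+\sqrt{ne_A}\lesssim\sqrt{n\kappa}.
\]
By~\eqref{eq:hybrid} and the last assertion of Lemma~\ref{lem:marton}, it follows that $\|\rho-\E\eta\|_{W_1}\lesssim\sqrt{n\kappa}$. Since $\E\eta=\sum_jp_j\xi^j$, this is the first inequality of part (c).
\end{proof}

\begin{proof}[Proof of Corollary A$'$]
We have $\Ent(p)\lesssim\eps n$. By Markov's inequality, the terms with $p_j<\e^{-\sqrt\eps\,n}$ have total weight $O(\sqrt\eps)$. Replace each of them by a term of largest weight. At most $\e^{\sqrt\eps\,n}$ distinct terms remain. The mixture moves by $O(\sqrt\eps)$ in $\dbar$, because any two product states are within distance $1$.
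\end{proof}

\begin{rmk}
The form of $H$ was used only in~\eqref{eq:round}. Adding any Hermitian operator $H'$ to $H$ adds at most $2\|H'\|$ to the right-hand side of that inequality. So Theorem A holds for $H+H'$ with $w(f)+2\|H'\|$ in place of $w(f)$.
\end{rmk}

\section{Estimates on the width}\label{sec:width}

Let $\gamma=(\gamma_i(y))_{i,y}$ have independent standard Gaussian entries, and put $\GW(f):=\E\max_x\langle\gamma,\nabla f(x)\rangle$. For two-point alphabets this is, up to normalization, the Gaussian width used in~\cite{Eld}. As in~\cite{Aus}, we may also view $\nabla f(x)$ as the function $y\mapsto\sum_i\partial_if(x,y_i)$ on $\prod_iK_i$ and give it the uniform norm.

\begin{lem}\label{lem:width}
\begin{enumerate}
\item[i)] $w(f)\le4\sqrt\pi\,\GW(f)$.
\item[ii)] Suppose that $|\partial_if|\le L$ for all $i$, and that the gradients $\nabla f(x)$ can be covered by at most $\e^{\eps n}$ sets of uniform diameter at most $\delta n$. Then $w(f)\le(4\delta+8L\sqrt\eps)n$.
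\item[iii)] Suppose that the sites have dimension at most $d$ and that $H=\sum_{1\le|T|\le k}h_T$, where $h_T$ acts on the sites in $T$. Then $H$ has the form~\eqref{eq:H} with
\[
w(f)\le C(d,k)\sum_{1\le|T|\le k-1}\Big(\sum_{i\notin T}\|h_{T\cup i}\|^2\Big)^{1/2}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $\Psi$ be a convex function on $\R^{K_i}$, and let $\zeta$ be a centred random difference of two probability vectors. Take an independent copy $\zeta'$ and an independent random sign $\epsilon$. The vector $\zeta-\zeta'$ lies in the convex hull of the vectors $2(\delta_y-\delta_{y'})$, so
\[
\E\Psi(\zeta)\le\E\Psi\big(\epsilon(\zeta-\zeta')\big)\le\max_{y,y'}\E\Psi\big(2\epsilon(\delta_y-\delta_{y'})\big).
\]
For $y\ne y'$, we may realize $\epsilon$ as the sign of $\gamma_i(y)-\gamma_i(y')$, and then $\E[\gamma_i\mid\epsilon]=\epsilon(\delta_y-\delta_{y'})/\sqrt\pi$. By Jensen's inequality the maximum above is at most $\E\Psi(2\sqrt\pi\,\gamma_i)$. Given an admissible $\nu$, use this conditionally on the past to replace $\nu_n,\nu_{n-1},\dots,\nu_1$ in turn by independent Gaussian vectors. We get $\E\|\nu\|_f\le2\sqrt\pi\,\E\|\gamma\|_f=4\sqrt\pi\,\GW(f)$.

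(ii) Let $\nu$ be admissible. Pairing $\nu$ with a sum of one-site functions gives the difference of its integrals against two product measures, which is at most twice its uniform norm. So restricting the maximum in $\|\nu\|_f$ to one representative gradient from each set of the cover loses at most $4\delta n$. What remains is a maximum of at most $\e^{2\eps n}$ martingales with increments bounded by $4L$. By the Azuma--Hoeffding bound on their moment generating functions, its mean is at most $4L\sqrt{2n\cdot2\eps n}$.

(iii) Fix, for each dimension up to $d$, a finite measurement that spans the Hermitian operators. Then $h_T=\hat f_T$ for a function $f_T$ of $x_T$ with $\max|f_T|\le C(d,k)\|h_T\|$. Let $f:=\sum_{|T|\ge2}f_T$. For admissible $\nu$,
\[
\langle\nu,\nabla f(x)\rangle=\sum_{1\le|T|\le k-1}\Big[\sum_{i\notin T}\sum_y\nu_i(y)f_{T\cup i}(x_T,y)\Big].
\]
For fixed $T$ and $x_T$, the bracket is a martingale whose $L^2$ norm is at most $2(\sum_i\max|f_{T\cup i}|^2)^{1/2}$. Bound the maximum over $x_T$ by a sum, whose number of terms depends only on $d$ and $k$.
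\end{proof}

If there are $m$ terms of norm at most one, part (iii) and Cauchy--Schwarz give $w(f)=O(n^{(k-1)/2}m^{1/2})$.

Part (i) reaches models for which this estimate is empty. Put a qubit on each of the $n=\binom N2$ edges of the complete graph, and let $f$ be the number of triangles divided by $N$. With reference points $0$, the gradient consists of the off-diagonal entries of $G^2/N$, where $G$ is the adjacency matrix. This matrix has trace norm at most $N$, and a symmetric Gaussian matrix has expected operator norm $O(\sqrt N)$. Hence $w(f)=O(N^{3/2})=O(n^{3/4})$, as in~\cite{Eld}. So Theorem A applies to the triangle exponential random graph model in any transverse field.

\section{Two-body Hamiltonians}\label{sec:two}

\subsection{Proof of Theorem B}

We identify a unit vector $\psi\in\C^d$ with the projection onto it. By Carath\'eodory's theorem there is a finitely supported probability measure $\pi$ on unit vectors for which $\int\psi^{\otimes3}\,d\pi$ agrees with its value under the uniform measure. That value is the sum of the six permutation operators divided by $d(d+1)(d+2)$. On every site we use the measurement $M(\psi):=d\,\pi(\psi)\,\psi$.

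The formulas for the second and third moments give two identities, familiar from classical shadow estimation~\cite{HKP}. For any operator $a$,
\begin{equation}\label{eq:unbiased}
\sum_\psi\tr[aM(\psi)]\,\big((d+1)\psi-I\big)=a.
\end{equation}
For any state $q$ and any traceless operator $O$,
\begin{equation}\label{eq:third}
\sum_\psi\tr[qM(\psi)]\,|\tr O\psi|^2=\frac{\tr OO^*+\tr qOO^*+\tr qO^*O}{(d+1)(d+2)}\le\frac{3\tr OO^*}{(d+1)^2}.
\end{equation}

\begin{proof}[Proof of Theorem B]
Measure $\omega$, so that each $X_i$ is a rank-one projection. Let $q_i:=\omega_i^{X_{[i-1]}}$ and $\xi:=\bigotimes_iq_i$. Then $\E q_i=\omega_i$, and $\E S(\xi)\ge S(\omega)$ by~\eqref{eq:chain}.

Put $\hat X_i:=(d+1)X_i-I$. By~\eqref{eq:unbiased}, we have $\E[\hat X_i\mid X_{[i-1]}]=q_i$ and $\E[\hat X_i\otimes\hat X_j]=\omega_{ij}$ for $i\ne j$. Therefore
\[
\omega_{ij}-\sigma_{ij}=\E\big[(\hat X_i-q_i)\otimes q_j\big]\qquad(i<j).
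\]

Fix $j$, and let $r:=\sqrt{d\log d}$. By duality it suffices to show that
\begin{equation}\label{eq:dual}
\sum_{i<j}\tr\big[g_i(\omega_{ij}-\sigma_{ij})\big]\le9r
\end{equation}
whenever the $g_i$ are Hermitian operators on the pairs $(i,j)$ with $\sum_i\|g_i\|^2\le1$. The terms with $\|g_i\|>1/r$ contribute at most $2\sum r\|g_i\|^2\le2r$. We now assume that $\|g_i\|\le1/r$ for all $i$, and prove the bound $7r$.

Define Hermitian operators on site $j$ by
\[
W_i:=\tr_i\big[g_i\big((\hat X_i-q_i)\otimes I\big)\big],\qquad W:=\sum_{i<j}W_i .
\]
The left-hand side of~\eqref{eq:dual} is $\E\tr q_jW\le\E\lambda_{\max}(W)$. The $W_i$ are martingale differences. Since $\hat X_i-q_i=(d+1)(X_i-\E[X_i\mid X_{[i-1]}])$, they satisfy $\|W_i\|\le2(d+1)\|g_i\|\le3d/r$.

To bound their variances, let $g_i^0:=g_i-(I/d)\otimes\tr_ig_i$. Then $\tr_ig_i^0=0$ and $\|g_i^0\|\le2\|g_i\|$. The operator $W_i$ equals $(d+1)\tr_i[g_i^0(X_i\otimes I)]$ minus its conditional mean. Fix a unit vector $v$ and an orthonormal basis $(b)$ on site $j$. The partial matrix elements $O_b:=\langle b|g_i^0|v\rangle$ are traceless operators on site $i$, and
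\[
\sum_b\tr O_bO_b^*=\tr\big[(g_i^0)^2\,(I\otimes|v\rangle\langle v|)\big]\le4d\|g_i\|^2 .
\]
Centring can only decrease a second moment, so~\eqref{eq:third} gives
\[
\E\big[\|W_iv\|^2\,\big|\,X_{[i-1]}\big]\le(d+1)^2\sum_b\E\big[|\tr O_bX_i|^2\,\big|\,X_{[i-1]}\big]\le12d\|g_i\|^2 .
\]

We finish by the method of Ahlswede and Winter~\cite{AW}. Let $\theta:=r/(3d)$, so that $\theta\|W_i\|\le1$. Since $\e^x\le1+x+x^2$ on $[-1,1]$, we have
\[
\E\big[\e^{\theta W_i}\,\big|\,X_{[i-1]}\big]\le\exp\big(12d\theta^2\|g_i\|^2\big)\,I .
\]
Removing the $W_i$ one at a time, last first, with the Golden--Thompson inequality, we obtain $\E\tr\e^{\theta W}\le d\exp(12d\theta^2)$. Hence
\[
\E\lambda_{\max}(W)\le\frac{\log d}\theta+12d\theta=3r+4r.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary B$'$]
Apply Theorem B to a top eigenstate of $H$, or to the Gibbs state of $\beta H$. The one-site terms have the same expectation in $\omega$ and $\sigma$. By Cauchy--Schwarz in $i$ for each $j$,
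\[
\tr H\omega-\E\tr H\xi\le9\sqrt{d\log d}\,\sum_j\Big(\sum_{i<j}\|h_{ij}\|^2\Big)^{1/2}.
\]
Together with $\E S(\xi)\ge S(\omega)$, this gives both bounds. On a graph with $m=n\Delta/2$ edges, the sum over $j$ is at most $\sqrt{nm}=m\sqrt{2/\Delta}$, and $9\sqrt2<13$.
\end{proof}

\subsection{Sharpness}

\begin{prop}\label{prop:sharp}
\begin{enumerate}
\item[i)] Let $\Delta\ge2$ be a power of two. There is a two-body qubit Hamiltonian on the complete bipartite graph $K_{\Delta,\Delta}$, with edge terms of norm one, for which $\lambda_{\max}(H)-\max_\xi\tr H\xi$ is at least $1/(5\sqrt\Delta)$ per edge.
\item[ii)] There is a two-body Hamiltonian on the complete graph with $d$ sites of dimension $d$, with edge terms of norm one, for which this difference is at least $1$ per edge.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $A$ and $B$ be the two sides of the graph, and let $J$ be a $\Delta\times\Delta$ Hadamard matrix, so that $J_{ij}=\pm1$ and $\|J\|=\sqrt\Delta$. With $\mathsf X,\mathsf Y,\mathsf Z$ the Pauli matrices, put
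\[
H:=\sum_{i\in A,\,j\in B}J_{ij}\mathsf X_i\mathsf X_j+\sqrt\Delta\sum_{v\in A\cup B}\mathsf Z_v .
\]
In a product state, let $x_v$ and $z_v$ be the expectations of $\mathsf X_v$ and $\mathsf Z_v$. Then $x_v^2+z_v^2\le1$, and the energy is at most
\[
\sqrt\Delta\sum_v\Big(\frac{x_v^2}2+z_v\Big)\le\sqrt\Delta\sum_v\Big(\frac{1-z_v^2}2+z_v\Big)\le2\Delta^{3/2}.
\]

As in~\cite{AGMS}, we improve on the best product state by applying commuting two-site gates. Consider
\[
\exp\Big(-\frac{\mathrm i\,t}2\sum_{i\in A,\,j\in B}J_{ij}\mathsf Y_i\mathsf X_j\Big)\,|0\cdots0\rangle .
\]
In the joint eigenbasis of the $\mathsf X_j$, $j\in B$, their values $x\in\{\pm1\}^B$ are uniformly distributed. Given $x$, the site $i\in A$ has $\langle\mathsf X_i\rangle=\sin(t(Jx)_i)$ and $\langle\mathsf Z_i\rangle=\cos(t(Jx)_i)$. Averaging over $x$ gives
\[
\langle\mathsf X_i\mathsf X_j\rangle=J_{ij}\sin t\,\cos^{\Delta-1}t,\qquad\langle\mathsf Z_i\rangle=\cos^\Delta t .
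\]
The same calculation in the eigenbasis of the $\mathsf Y_i$, $i\in A$, gives $\langle\mathsf Z_j\rangle=\cos^\Delta t$ for $j\in B$.

Choose $t\in(0,\pi/2)$ with $\sin t=1/(3\sqrt\Delta)$. Then $\cos^\Delta t\ge17/18$ by Bernoulli's inequality, and the energy is at least $\frac73\cdot\frac{17}{18}\Delta^{3/2}>\frac{11}5\Delta^{3/2}$. The graph has $\Delta^2$ edges, so the claim follows.

(ii) Let $h_{ij}$ be minus the operator that swaps sites $i$ and $j$. Each $h_{ij}$ has expectation $1$ in the antisymmetric state, and expectation $-\tr\xi_i\xi_j\le0$ in a product state.
\end{proof}

For $\beta$ times the Hamiltonian in (i), where $n=2\Delta$, Lemma~\ref{lem:width} gives $w(f)=O(\beta n\sqrt\Delta)$. The mean-field error in $\log Z$ is at least $\beta n\sqrt\Delta/10-n\log2$. So part (a) of Theorem A is attained up to a constant factor once $\beta\sqrt\Delta$ is large.

In the antisymmetric state of (ii), every two-site marginal is at trace-norm distance at least $1$ from every separable state. So the right-hand side in Theorem B cannot be smaller than $d-1$. The two examples do not determine the joint dependence on $d$ and $\Delta$.

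\begin{ques}
For $\Delta$ much larger than $d$, is the worst error per edge of order $\sqrt{d/\Delta}$, up to logarithms, or is it closer to $1/\sqrt\Delta+d/\Delta$?
\end{ques}

\section{The product states in the mixture}\label{sec:fixed}

For a product state $\xi$, the effective field at site $i$ and the response to it are
\[
H_i(\xi):=\tr_{[n]\setminus i}\Big[H\Big(I_i\otimes\bigotimes_{j\ne i}\xi_j\Big)\Big],\qquad
F_i(\xi):=\frac{\e^{H_i(\xi)}}{\tr\e^{H_i(\xi)}} .
\]
The Hartree equations are $\xi_i=F_i(\xi)$. Their classical versions describe the terms of the mixtures in~\cite{EG} and~\cite[Section 4]{Aus}. As in those papers, we need a bound on second derivatives. Let $L$ be such that
\[
\Big|\sum_{i\ne j}\tr\Big[H\Big(\zeta_i\otimes\zeta_j\otimes\bigotimes_{k\ne i,j}\xi_k\Big)\Big]\Big|\le L\sum_i\|\zeta_i\|_1^2
\]
for all product states $\xi$ and all traceless Hermitian operators $\zeta_i$. For a two-body Hamiltonian one may take $L$ to be the operator norm of the symmetric matrix $(\|h_{ij}\|)$.

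\begin{prop}
Every product state satisfies
\[
\sum_i\D\big(\xi_i\,\|\,F_i(\xi)\big)\le4(1+L)\,\D(\xi\,\|\,\rho).
\]
In particular, for the states $\xi^j$ of Theorem A, the left-hand side has mean at most $4C(1+L)\kappa$ under the weights $p$.
\end{prop}

\begin{proof}
Let $G$ be the left-hand side. Put $\zeta_i:=F_i(\xi)-\xi_i$ and $\xi(t):=\bigotimes_i(\xi_i+t\zeta_i)$ for $0\le t\le1$. The first derivative of $\tr H\xi(t)$ at zero is $\sum_i\tr H_i(\xi)\zeta_i$. By Pinsker's inequality, its second derivative is at most $2LG$ in absolute value. The concavity of entropy and identity~\eqref{eq:gibbs} for a single site give
\[
\Phi(\xi(t))-\Phi(\xi)\ge t\sum_i\big[\tr H_i(\xi)\zeta_i+S(F_i(\xi))-S(\xi_i)\big]-Lt^2G=(t-Lt^2)G .
\]
The left-hand side is at most $\log Z-\Phi(\xi)=\D(\xi\,\|\,\rho)$. Now take $t=1/(2+2L)$.
\end{proof}

\section{Large deviations for the spectrum}\label{sec:ld}

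The original purpose of~\cite{CD} was to estimate the probability of an event $\{f\ge E\}$. The corresponding quantum problem is to estimate the number $N(E)$ of eigenvalues of $\hat f$ that are at least $E$, counted with multiplicity. The mean-field prediction for $\log N(E)$ is
\[
s(E):=\max\big\{S(\xi):\ \xi\text{ a product state},\ \tr\hat f\xi\ge E\big\},
\]
where an empty maximum is zero. This function need not be concave, so the prediction does not follow from part (a) of Theorem A by a Legendre transform.

Let $c_i$ be the largest change in $f$ that can result from changing only the $i$th coordinate, and put $\Lambda^2:=\sum_ic_i^2$.

\begin{prop}
Let $u>\Lambda$. If $N(E)\ge1$, then
\[
\log N(E)\le s(E-3u)+\Big(\frac{w(f)}u+\frac{\Lambda^2}{u^2}\Big)\log\dim\HH .
\]
If some product state has $\tr\hat f\xi\ge E+u$, then $N(E)\ge1$ and
\[
\log N(E)\ge s(E+u)-\frac{\Lambda^2}{u^2}\log\dim\HH-\log2 .
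\]
\end{prop}

When the sites have bounded dimension, the $c_i$ are bounded and $w(f)=o(n)$, we may choose $u=o(n)$ so that both error terms are $o(n)$.

\begin{proof}
Define isometries $V_i:\HH_i\to\HH_i\otimes\C^{K_i}$ by $V_i\phi:=\sum_yM_i(y)^{1/2}\phi\otimes|y\rangle$, and let $V:=\bigotimes_iV_i$. If $F$ is multiplication by $f$ on the larger space, then $\hat f=V^*FV$.

Let $\Pi_i$ be the projection $V_iV_i^*$, acting on the $i$th factor. Choose a function that does not depend on $x_i$ and is within $c_i/2$ of $f$, and let $F^{(i)}$ be multiplication by it. Then $F^{(i)}$ commutes with $\Pi_i$, so $(1-\Pi_i)FV=(1-\Pi_i)(F-F^{(i)})V$. Since $1-VV^*\le\sum_i(1-\Pi_i)$, it follows that
\[
\|FV-V\hat f\|=\|(1-VV^*)FV\|\le\Lambda/2 .
\]
Let $P$ be the spectral projection of $\hat f$ on $[E,\infty)$, and let $Q$ be that of $F$ on $(-\infty,E-u]$. Differentiating $\e^{t(F-E)}QVP\e^{-t(\hat f-E)}$ in $t$ and integrating shows that
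\[
QVP=\int_0^\infty\e^{t(F-E)}Q\,(V\hat f-FV)\,P\e^{-t(\hat f-E)}\,dt .
\]
Hence $\|QVP\|\le\Lambda/(2u)$.

For the upper bound, measure the state $\omega:=P/N(E)$. The last estimate gives $\PP(f(X)\le E-u)\le\Lambda^2/(4u^2)$. Define $\xi$ and $\nu$ as in Lemma~\ref{lem:round}, with $Y_i=X_{[i-1]}$. The martingale $\langle\nu,\nabla f(x^0)\rangle$ has variance at most $\Lambda^2/4$, and $\E\|\nu\|_f\le w(f)$. By~\eqref{eq:pointwise}, we therefore have $\tr\hat f\xi\ge E-3u$ outside an event of probability at most $w(f)/u+\Lambda^2/u^2$. Now~\eqref{eq:chain} gives $\log N(E)=S(\omega)\le\E S(\xi)$, and the upper bound follows.

For the lower bound, let $\xi$ attain $s(E+u)$. Measuring $\xi$ produces independent outcomes $X_i$. Since $\hat f^2\le V^*F^2V$, the variance of $\hat f$ in the state $\xi$ is at most the variance of $f(X)$, which is at most $\Lambda^2/4$ by the Efron--Stein inequality. Thus $\tr\xi(1-P)\le\Lambda^2/(4u^2)<1$, and in particular $P\neq0$. Replacing $\xi$ by $P\xi P+(1-P)\xi(1-P)$ does not decrease its entropy, so
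\[
S(\xi)\le\log2+\log N(E)+\tr[\xi(1-P)]\,\log\dim\HH.\qedhere
\]
\end{proof}

This proposition concerns the law of $\hat f$ in the maximally mixed state. For another product state $\lambda$, the quantities $\tr\lambda\e^{\hat f}$ and $\tr\e^{\hat f+\log\lambda}$ differ, and Theorem A evaluates only the second.

\begin{ques}
What is the large deviation rate of a low-complexity observable $\hat f$ when it is measured in a general product state?
\end{ques}

\begin{thebibliography}{99}

\bibitem{AW} R. Ahlswede and A. Winter. Strong converse for identification via quantum channels. \emph{IEEE Trans. Inform. Theory} 48 (2002).

\bibitem{AGMS} A. Anshu, D. Gosset, K. J. Morenz Korol and M. Soleimanifar. Improved approximation algorithms for bounded-degree local Hamiltonians. \emph{Phys. Rev. Lett.} 127 (2021).

\bibitem{Aug} F. Augeri. A transportation approach to the mean-field approximation. \emph{Probab. Theory Related Fields} 180 (2021).

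\bibitem{Aus} T. Austin. The structure of low-complexity Gibbs measures on product spaces. \emph{Ann. Probab.} 47 (2019).

\bibitem{Ber} T. Bergamaschi. Improved product-state approximation algorithms for quantum local Hamiltonians. In \emph{Proc. ICALP} (2023).

\bibitem{BH} F. G. S. L. Brand\~ao and A. W. Harrow. Product-state approximations to quantum states. \emph{Comm. Math. Phys.} 342 (2016).

\bibitem{BCGW} S. Bravyi, A. Chowdhury, D. Gosset and P. Wocjan. Quantum Hamiltonian complexity in thermal equilibrium. \emph{Nature Physics} 18 (2022).

\bibitem{CL} N. Cesa-Bianchi and G. Lugosi. On prediction of individual sequences. \emph{Ann. Statist.} 27 (1999).

\bibitem{CD} S. Chatterjee and A. Dembo. Nonlinear large deviations. \emph{Adv. Math.} 299 (2016).

\bibitem{DMTL} G. De Palma, M. Marvian, D. Trevisan and S. Lloyd. The quantum Wasserstein distance of order 1. \emph{IEEE Trans. Inform. Theory} 67 (2021).

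\bibitem{Eld} R. Eldan. Gaussian-width gradient complexity, reverse log-Sobolev inequalities and nonlinear large deviations. \emph{Geom. Funct. Anal.} 28 (2018).

\bibitem{EG} R. Eldan and R. Gross. Decomposition of mean-field Gibbs distributions into product measures. \emph{Electron. J. Probab.} 23 (2018).

\bibitem{FSV} M. Fannes, H. Spohn and A. Verbeure. Equilibrium states for mean field models. \emph{J. Math. Phys.} 21 (1980).

\bibitem{HKP} H.-Y. Huang, R. Kueng and J. Preskill. Predicting many properties of a quantum system from very few measurements. \emph{Nature Physics} 16 (2020).

\bibitem{KS} G. Kozma and W. Samotij. Lower tails via relative entropy. \emph{Ann. Probab.} 51 (2023).

\bibitem{KP} M. Kwan and H. T. Pham. Nonlinear lower-tail large deviations at criticality. arXiv:2610.10233 (2026).

\bibitem{LEG} C. T. Li and A. El Gamal. Strong functional representation lemma and applications to coding theorems. \emph{IEEE Trans. Inform. Theory} 64 (2018).

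\bibitem{Lieb} E. H. Lieb. The classical limit of quantum spin systems. \emph{Comm. Math. Phys.} 31 (1973).

\bibitem{RW} G. A. Raggio and R. F. Werner. Quantum statistical mechanics of general mean field systems. \emph{Helv. Phys. Acta} 62 (1989).

\bibitem{RT} P. Raghavendra and N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. In \emph{Proc. SODA} (2012).

\bibitem{RST} A. Rakhlin, K. Sridharan and A. Tewari. Sequential complexities and uniform martingale laws of large numbers. \emph{Probab. Theory Related Fields} 161 (2015).

\bibitem{Wat} J. Watrous. \emph{The Theory of Quantum Information}. Cambridge University Press, 2018.

\bibitem{WVHC} M. M. Wolf, F. Verstraete, M. B. Hastings and J. I. Cirac. Area laws in quantum systems: mutual information and correlations. \emph{Phys. Rev. Lett.} 100 (2008).

\end{thebibliography}

\end{document}
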